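# Oliver's $p$-group conjecture for all primes $p\ge 5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oliver conjectured in 2004 that, for every finite $p$-group $S$ with $p$ odd, the Thompson subgroup $J(S)$ lies in a characteristic subgroup $\mathfrak X(S)$ defined by commutator conditions. We prove this for all $p\ge5$, in a stronger form whose commutator condition does not depend on $p$. The main step shows that a $p$-group with an offender on a faithful module has a nontrivial normal subgroup acting cubically. The proof is self-contained and does not use the classification of finite simple groups. For $p=3$ we obtain only partial results.

## 1. Introduction

Throughout, $p$ is an odd prime, groups are finite, and modules are finite-dimensional.

Glauberman, Guralnick, Lynd and Navarro [GGLN] proved that if $O_{p'}(L)=1$, then an automorphism of $L$ of $p$-power order that centralizes a Sylow $p$-subgroup is inner. As they explain, the local counterpart of their theorem comes from the vanishing of the higher limits of the center functor of a saturated fusion system. In his work on the Martino–Priddy conjecture, Oliver [O1] proposed a statement about $p$-groups alone that would explain this vanishing.

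Let $S$ be a $p$-group, and let $J(S)$ be the subgroup generated by its elementary abelian subgroups of largest order. Write $[W,Q;m]=[W,Q,\dots,Q]$, with $m$ copies of $Q$. For $k\ge3$, let $\mathfrak X_k(S)$ be the largest subgroup of $S$ admitting a series
$$1=Q_0\le Q_1\le\dots\le Q_n=\mathfrak X_k(S)$$
of normal subgroups of $S$ such that
$$[\Omega_1(C_S(Q_{i-1})),Q_i;k-1]=1\qquad(1\le i\le n).$$
Oliver's subgroup is $\mathfrak X(S)=\mathfrak X_p(S)$. The notation $\mathfrak X_k$ is from [L].

**Conjecture** (Oliver [O1, Conjecture 3.9]). $J(S)\le\mathfrak X(S)$.

Oliver showed that this conjecture implies the vanishing above, and hence the existence and uniqueness of centric linking systems at odd primes. Those consequences were later proved by other methods [C, O2, GlL], but the conjecture itself remained open for every odd prime.

Let $G$ be a $p$-group and $V$ a faithful $\mathbb F_pG$-module. An *offender* is an abelian subgroup $E\ne1$ of $G$ with $|E||C_V(E)|\ge|V|$. A subgroup $E$ is *quadratic* if $[V,E,E]=0$, and an element $g\neq 1$ is *quadratic* if $(g-1)^2=0$.

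### Previous results

Green, Héthelyi and Lilienthal [GHL] showed that Oliver's conjecture is equivalent to the following statement: if $G$ has an offender on $V$, then $(z-1)^{p-1}=0$ for some $z\in Z(G)$ of order $p$. Here $G$ plays the role of $S/\mathfrak X(S)$. The stronger *Quadratic Conjecture* of [GHM2] asks for $(z-1)^2=0$. The main known cases restrict the structure of $G$:

- class at most $2$ [GHL];
- class at most $4$, metabelian, or of maximal class [GHM1];
- generated by abelian normal subgroups, or a Sylow subgroup of a symmetric or general linear group [GHM2];
- class at most $\log_2(p-2)+1$ [L];
- class at most $p+2$, by Duan and An [DA2], who also proved the Quadratic Conjecture for groups of maximal class [DA1].

Green and Lynd [GrL] showed that a proposed approach through weak closure fails in general.

### New results

**Theorem A.** *Let $p\ge5$ and let $S$ be a $p$-group. Then*
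$$J(S)\le\mathfrak X_4(S)\le\mathfrak X(S).$$
*More generally, $\mathfrak X_4(S)$ contains every abelian subgroup of $S$ of largest order and every abelian subgroup of $S$ of largest rank.*

Theorem A follows from a result with no hypothesis on the structure of $G$.

**Theorem B.** *Let $p$ be odd, and let the $p$-group $G$ have an offender on the faithful $\mathbb F_pG$-module $V$. Then $G$ has a nontrivial elementary abelian normal subgroup $D$, generated by quadratic elements, such that $[V,D,D,D]=0$. In particular, $(z-1)^3=0$ for some $z\in Z(G)$ of order $p$.*

For $p=3$, Oliver's conjecture coincides with the Quadratic Conjecture, and we do not prove it. We do prove the following for all odd primes.

**Theorem C.** *Let $G$ and $V$ be as in Theorem B, and let $M$ be a normal subgroup of $G$ that contains an offender.*

1. *$M$ contains a quadratic offender $E$ that is normal in $\langle E^G\rangle$.*
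2. *If $M$ has class at most $2$, then $Z(G)$ contains a quadratic element.*

For $p\ge5$, the existence of an offender as in (1) is due to Lynd [L]. Our proof also covers $p=3$. Part (2) was known for abelian $M$ [GHM1].

### Method

We extend scalars to the field of rational functions on $V$ and study operators through their effect on the generic vector $v$. A descent along a chain of abelian normal subgroups produces a $G$-invariant family of commuting operators whose pairwise products kill $v$. Differentiation shows that their triple products vanish. Taking leading coefficients then returns us to elements of $G$.

The descent, in Section 4, is the main new idea. The use of limits of subspaces in Section 2 follows Alperin and Glauberman [AG] and Lynd [L]. The leading coefficient argument is an elementary case of the fixed point principle of Kollár and Szabó [KS].

## 2. Quadratic offenders

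In Sections 2–4, $V$ is an $\mathbb F_p$-space and $G\le GL(V)$ is a $p$-group. For endomorphisms we write $[x,y]=xy-yx$. Products and brackets of subspaces denote linear spans.

The first lemma is a standard case of Timmesfeld's replacement theorem [T].

**Lemma 2.1.** *An offender that is minimal under inclusion is quadratic.*

*Proof.* Let $E$ be a minimal offender and put $C=C_V(E)$. Fix $w\in V$. Let $W$ be the span of the vectors $(g-1)w$ for $g\in E$, and let $E_0=C_E(W)$.

Since $E$ is abelian, $(g-1)w\in C$ if and only if $(g-1)W=0$. So $E_0$ is the stabilizer of $w+C\in V/C$, and
$$|E:E_0|\le|W+C:C|.$$
As $W+C\le C_V(E_0)$, we get $|E_0||C_V(E_0)|\ge|E||C|\ge|V|$.

Also $W+C\le[V,E]+C<V$, because $E$ is a $p$-group and $V/C\ne0$. Hence $|E:E_0|<|V:C|\le|E|$, and $E_0\ne1$. Thus $E_0$ is an offender, so $E_0=E$. This holds for every $w$. ∎

Call a subspace $e\subseteq\operatorname{End}(V)$ a *quadratic space* if $ee=0$ and $1+e\subseteq G$. The groups $1+e$ are exactly the quadratic subgroups of $G$. Call $e$ *large* if
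$$e\ne0\quad\text{and}\quad\dim e\ge\dim eV.$$

For a subgroup $E$, the space $[V^*,E]$ is the annihilator of $C_V(E)$. Thus quadratic offenders on $V$ correspond to large quadratic spaces on $V^*$. Also, $[V,D;m]=0$ if and only if $[V^*,D;m]=0$. By Lemma 2.1, after replacing $V$ by $V^*$, **it suffices to prove Theorems B and C with large quadratic spaces in place of offenders.**

**Lemma 2.2.** *Let $e$ be a quadratic space. If $y^2=0$ and $1+y$ normalizes $e$, then $[y,e]\subseteq e$ and $eye=0$.*

*Proof.* For $x\in e$, both elements
$$(1\pm y)x(1\mp y)=x\pm[y,x]-yxy$$
lie in $e$. Since $p$ is odd, $[y,x]\in e$. For $x'\in e$ we then have $x'yx=x'[y,x]=0$. ∎

The next proposition proves Theorem C(1).

**Proposition 2.3.** *Let $M\trianglelefteq G$. If $1+e\le M$ for some large quadratic space $e$, then $e$ can be chosen so that, in addition, $1+e$ is normal in its normal closure in $G$.*

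*Proof.* The $p$-group $G\times G$ acts on $\operatorname{End}(V)$ by left and right multiplication. So $\operatorname{End}(V)$ has a basis $f_1,f_2,\dots$ such that $(g-1)f_i$ and $f_i(g-1)$ lie in $\langle f_1,\dots,f_{i-1}\rangle$ for all $g\in G$.

Define the *height* of a nonzero $\omega\in\bigwedge^d\operatorname{End}(V)$ to be the largest sum $i_1+\dots+i_d$ for which $f_{i_1}\wedge\dots\wedge f_{i_d}$ occurs in $\omega$. The height of a $d$-dimensional subspace $e$ is the height of a generator of $\bigwedge^de$.

Choose a large quadratic space $e$ of least height subject to $E=1+e\le M$. Put $d=\dim e$ and $N=\langle E^G\rangle$. Suppose that $E$ is not normal in $N$.

*Step 1: a conjugating element.* Let $\Omega$ be the union of the $G$-conjugates of $E$, and put $H=\langle\Omega\cap N_G(E)\rangle$. Then $E\trianglelefteq H<N$. Take a subnormal series
$$H=H_0\trianglelefteq H_1\trianglelefteq\dots\trianglelefteq H_s=N.$$
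Let $i$ be least such that there exists $b\in(\Omega\cap H_i)\setminus H$. Then $b$ normalizes $\Omega\cap H_{i-1}=\Omega\cap H$, and so normalizes $H$. It does not normalize $E$, since $b\notin H$.

Write $b=1+y$, so that $y^2=0$. For $\lambda\in\mathbb F_p$ put
$$e(\lambda)=(1+\lambda y)\,e\,(1-\lambda y).$$
The groups $1+e(\lambda)$ are normal in $H$, so they normalize one another. Moreover $e(1)\ne e$. Since $p$ is odd,
$$L:=e+[y,e]+yey=e(0)+e(1)+e(-1).$$

*Step 2: if $u\in L$ and $u^2=0$, then $1+u\in N$.* Lemma 2.2 gives $e\,e(1)\,e=0$, which says that $eyeye=0$. Together with $ee=0$ and $y^2=0$, this gives $ey^iey^je=0$ for all $i,j\ge0$. Therefore $LLL=0$.

Write $u=u_1+u_2+u_3$ with summands in $e(0)$, $e(1)$ and $e(-1)$. Then
$$(1+u_1)(1+u_2)(1+u_3)=1+u+\tfrac12u^2+\tfrac12\sum_{i<j}[u_i,u_j].$$
If $u^2=0$, it follows that
$$1+u=(1+u_1)(1+u_2)(1+u_3)\prod_{i<j}\bigl(1-\tfrac12[u_i,u_j]\bigr).$$
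By Lemma 2.2, every factor on the right lies in one of the groups $1+e(\lambda)$.

*Step 3: passing to a limit.* Let $F=\mathbb F_p(t)$, and let $\mathcal O\subset F$ be the valuation ring at $t=\infty$. For an $\mathbb F_p$-space $W$ and an $F$-subspace $U\subseteq W\otimes F$, let $U^\infty\subseteq W$ be the reduction of $U\cap(W\otimes\mathcal O)$ modulo the maximal ideal. This intersection is a direct summand of $W\otimes\mathcal O$, because the quotient is torsion-free. Hence $\dim U^\infty=\dim_FU$.

Put
$$U=(1+ty)(e\otimes F)(1-ty)\subseteq L\otimes F,\qquad\bar e=U^\infty.$$
Then $\bar e\subseteq L$, $\dim\bar e=d$ and $\bar e\bar e=0$. By Step 2, $1+\bar e\le N\le M$. Also
$$\bar eV\subseteq\bigl((1+ty)(eV\otimes F)\bigr)^\infty,$$
so $\dim\bar eV\le\dim eV$. Thus $\bar e$ is a large quadratic space.

Let $\omega$ generate $\bigwedge^de$. Conjugation by $1+ty$ sends $\omega$ to a generator
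$$\omega(t)=\omega+t\omega_1+\dots+t^r\omega_r\qquad(\omega_r\ne0)$$
of $\bigwedge^dU$. Here $r>0$, because $e(1)\ne e$. The wedge of an $\mathcal O$-basis of $U\cap(\operatorname{End}(V)\otimes\mathcal O)$ is a unit multiple of $t^{-r}\omega(t)$. So $\omega_r$ generates $\bigwedge^d\bar e$.

The nonconstant terms of $(1+ty)f_i(1-ty)$ involve only $f_1,\dots,f_{i-1}$. Hence $\omega_r$ has smaller height than $\omega$. This contradicts the choice of $e$. ∎

## 3. The generic vector

Choose a basis $t_1,\dots,t_n$ of $V^*$ such that
$$gt_i\in t_i+\langle t_{i+1},\dots,t_n\rangle\qquad(g\in G).\tag{3.1}$$
Let $v_1,\dots,v_n$ be the dual basis of $V$. Put
$$P=\operatorname{Sym}(V^*)=\mathbb F_p[t_1,\dots,t_n],\qquad K=\mathbb F_p(t_1,\dots,t_n).$$
For an $\mathbb F_p$-space $W$ write $W_K=W\otimes K$. The algebra $\operatorname{End}(V)_K$ acts $K$-linearly on $V_K$. The *generic vector* is
$$v=\sum_iv_i\otimes t_i\in V_K.$$
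If $0\ne x\in\operatorname{End}(V)$, then $xv\ne0$. We use two further structures.

**A semilinear action.** The group $G$ acts on $K$ by field automorphisms. Let it act diagonally on $V_K$ and $\operatorname{End}(V)_K$:
$$g*(w\otimes\kappa)=gw\otimes g\kappa,\qquad g*(x\otimes\kappa)=gxg^{-1}\otimes g\kappa.$$
This action respects products of operators and the action of operators on vectors. It satisfies $g*v=v$, since $v$ is the identity tensor in $V\otimes V^*$. Juxtaposition without $*$ always denotes the $K$-linear action.

**Derivations.** The derivations $\partial_i=\partial/\partial t_i$ act on the factor $K$. They obey the Leibniz rule, preserve $W_K$ for every $\mathbb F_p$-subspace $W$, and satisfy $\partial_iv=v_i$.

The first lemma is a standard fact about generic kernels.

**Lemma 3.1.** *Let $W\subseteq\operatorname{End}(V)$ be a subspace. If $\xi\in W_K$ and $\xi v=0$, then $\xi V_K\subseteq W_Kv$.*

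*Proof.* Differentiating $\xi v=0$ gives $\xi v_i=-(\partial_i\xi)v$. ∎

**Lemma 3.2.** *Let $R\subseteq\operatorname{End}(V)$ be a commutative subalgebra and let $Y\subseteq R_K$. If $yy'v=0$ for all $y,y'\in Y$, then every product of three elements of $Y$ is zero.*

*Proof.* Differentiate $yy'v=0$ and multiply by $y''\in Y$. All operators involved lie in $R_K$, so
$$y''yy'v_i=-(\partial_iy)\,y''y'v-(\partial_iy')\,y''yv=0.\qquad∎$$

**Lemma 3.3.** *Let $\mathcal E$ be a set of quadratic spaces. Let $Y\subseteq\bigcup_{e\in\mathcal E}e_K$ contain a nonzero element and be closed under $*$ and under multiplication by $K$. Suppose that every product of $m$ elements of $Y$ is zero. Then $G$ has a nontrivial normal subgroup $D$, generated by elements of $\bigcup_{e\in\mathcal E}(1+e)$, with $[V,D;m]=0$.*

*Proof.* Order the monomials of $P$ lexicographically, with $t_1>\dots>t_n$. For $0\ne y\in\operatorname{End}(V)\otimes P$, let $\operatorname{lc}(y)\in\operatorname{End}(V)$ be the coefficient of the largest monomial occurring in $y$. By (3.1), each $g\in G$ sends a monomial to itself plus a combination of smaller monomials. Hence
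$$\operatorname{lc}(g*y)=g\operatorname{lc}(y)g^{-1}.$$

Let $\mathcal Y$ be the set of all $\operatorname{lc}(y)$ with $0\ne y\in Y\cap(\operatorname{End}(V)\otimes P)$. It is nonempty, by clearing denominators. It is invariant under conjugation by $G$, and it consists of nonzero elements of $\bigcup_{e\in\mathcal E}e$.

In a product $y_1\cdots y_m$, the coefficient of the product of the leading monomials is $\operatorname{lc}(y_1)\cdots\operatorname{lc}(y_m)$. So every product of $m$ elements of $\mathcal Y$ is zero.

Put $D=\langle1+\mathcal Y\rangle$, a nontrivial normal subgroup of $G$. For $g\in D$, the operator $g-1$ is a linear combination of nonempty products of elements of $\mathcal Y$. Thus $[V,D;m]=0$. ∎

## 4. The descent

Assume that $G$ has a large quadratic space. Choose one as in Proposition 2.3, and let $\mathcal E$ be its $G$-conjugacy class. Then
$$N=\langle1+e:e\in\mathcal E\rangle$$
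is normal in $G$ and normalizes every member of $\mathcal E$. By Lemma 2.2,
$$[e',e]\subseteq e\qquad(e,e'\in\mathcal E).\tag{4.1}$$

Let $A$ be maximal among the abelian normal subgroups of $G$ contained in $N$. Then $C_N(A)=A$. Otherwise $C_N(A)/A$ would contain a central subgroup of $G/A$ of order $p$, and its preimage would contradict maximality. In particular, $Z(N)\le A$.

Choose a chain of normal subgroups of $G$,
$$1=A_0<A_1<\dots<A_\ell=A,\qquad|A_{j+1}:A_j|=p,$$
with $A_h=Z(N)$ for some $h$. We use the following notation.

- $R_j\subseteq\operatorname{End}(V)$ is the commutative algebra spanned by $A_j$.
- $\mathfrak m_j$ is the nilpotent ideal of $R_j$ spanned by the elements $a-1$ with $a\in A_j$.
- For $e\in\mathcal E$, $e_j$ is the space of elements of $e$ that commute with $A_j$.

Thus $e_h=e$. Since $C_N(A)=A$, we also have $1+e_\ell\le A$, and so $e_\ell\subseteq R_\ell$. Nilpotency of $\mathfrak m_j$ gives:
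$$\text{if }0\ne w\in V_K,\text{ then some }s\in R_j\text{ satisfies }sw\ne0\text{ and }\mathfrak m_jsw=0.\tag{4.2}$$

**Lemma 4.1.** *Let $j<\ell$ and $a\in A_{j+1}\setminus A_j$. Put $\delta(x)=x-axa^{-1}$. For $e,e'\in\mathcal E$:*

1. *$\delta(e)\subseteq e\cap\mathfrak m_j\subseteq e_\ell$, and $e_j\cap\ker\delta=e_{j+1}$.*
2. *$\delta(gxg^{-1})=g\delta(x)g^{-1}$ for all $x\in e_j$ and $g\in G$.*
3. *$[e'_j,e_j]\subseteq e_{j+1}$.*

*Proof.* Note that $G$ centralizes $A_{j+1}/A_j$.

(1) Let $x\in e$. Since $a\in N$, we have $\delta(x)\in e$. Since $ee=0$,
$$1+\delta(x)=(1+x)\,a\,(1+x)^{-1}a^{-1}\in A_j.$$
So $\delta(x)\in\mathfrak m_j$. The other assertions hold because $A$ is abelian and $A_{j+1}=A_j\langle a\rangle$.

(2) We have $g^{-1}ag\in aA_j$, and $x$ commutes with $A_j$.

(3) Let $x\in e_j$ and $x'\in e'_j$. By (4.1), $[x',x]\in e_j$. The elements $\delta(x),\delta(x')\in R_j$ commute with $x$, with $x'$, and with each other. Hence
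$$a[x',x]a^{-1}=[x'-\delta(x'),\,x-\delta(x)]=[x',x].\qquad∎$$

For $0\le j\le\ell$, a $G$-invariant ideal $I$ of $R_j$, and $e\in\mathcal E$, define the $K$-space
$$X(e;j,I)=\{x\in(e_j)_K:\ xv\in I_Kv\ \text{ and }\ Ixv=0\}.$$
Since $g*v=v$,
$$g*X(e;j,I)=X(geg^{-1};j,I).\tag{4.3}$$
Call $(j,I)$ *admissible* if $X(e;j,I)\ne0$ for one, and hence every, $e\in\mathcal E$.

**Lemma 4.2.** *The pair $(h,\mathfrak m_h)$ is admissible.*

*Proof.* Recall that $e_h=e$. If a nonzero element of $e_K$ kills $v$, it lies in $X(e;h,\mathfrak m_h)$. Otherwise
$$\dim_Ke_Kv=\dim e\ge\dim eV,$$
and therefore $e_Kv=(eV)_K$.

Since $1\ne1+e\trianglelefteq N$, there is $0\ne z\in e$ with $1+z\in Z(N)=A_h$. By (4.2), there is $s\in R_h$ such that $u=szv$ is nonzero and $\mathfrak m_hu=0$. Now $u\in(\mathfrak m_h)_Kv$, and also $u=zsv\in(eV)_K=e_Kv$. Any $x\in e_K$ with $xv=u$ is a nonzero element of $X(e;h,\mathfrak m_h)$. ∎

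**Lemma 4.3.** *Let $x\in X(e;j,I)$ and $x'\in X(e';j,I)$. Choose $r,r'\in I_K$ with $xv=rv$ and $x'v=r'v$, and put*
$$\xi=x-r,\qquad\xi'=x'-r'.$$
*Then $\xi$ and $\xi'$ kill $v$ and commute with $(R_j)_K$, and*
$$\xi'\xi V_K\subseteq[e'_j,e_j]_K\,v.$$

*Proof.* The first two assertions follow from the definitions. By Lemma 3.1,
$$\xi V_K\subseteq(e_j)_Kv+(R_j)_Kv.$$
The operator $\xi'$ kills $(R_j)_Kv$. If $y\in(e_j)_K$, then $y$ commutes with $r'$, so
$$\xi'yv=[\xi',y]v=[x',y]v.\qquad∎$$

**Proposition 4.4.** *There are nonzero $K$-subspaces $Y(e)\subseteq(e_\ell)_K$, for $e\in\mathcal E$, such that*
$$g*Y(e)=Y(geg^{-1})\quad\text{and}\quad Y(e)Y(e')v=0$$
*for all $g\in G$ and $e,e'\in\mathcal E$.*

*Proof.* By Lemma 4.2, we may choose an admissible pair $(j,I)$ with $j$ as large as possible. Write $X(e)=X(e;j,I)$.

Suppose first that $j=\ell$. Put $Y(e)=X(e)$. In the notation of Lemma 4.3,
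$$xx'v=xr'v=r'xv=0.$$
Together with (4.3), this proves the proposition in this case.

Now suppose that $j<\ell$. Take $a$ and $\delta$ as in Lemma 4.1, extend $\delta$ $K$-linearly, and put
$$Y(e)=\delta(X(e))\subseteq(e\cap\mathfrak m_j)_K\subseteq(e_\ell)_K.$$
By Lemma 4.1(2) and (4.3), $g*Y(e)=Y(geg^{-1})$. By Lemma 4.1(1) and the maximality of $j$,
$$X(e)\cap\ker\delta\subseteq X(e;j+1,IR_{j+1})=0.$$
Hence $Y(e)\ne0$.

Let $x\in X(e)$ and $x'\in X(e')$, and put $c=\delta(x)$ and $c'=\delta(x')$. It remains to show that $cc'v=0$.

Take $\xi,\xi'$ as in Lemma 4.3. By that lemma and Lemma 4.1(3),
$$\xi'\xi V_K\subseteq(e_{j+1})_Kv.\tag{4.4}$$
Since $r$ and $r'$ commute with $a$,
$$\xi a=a\xi+ca,\qquad\xi'a=a\xi'+c'a.$$
Both $\xi$ and $\xi'$ kill $v$ and commute with $(R_j)_K$, which contains $c$. Therefore, for every $s\in R_j$,
$$\xi'\xi(sav)=\xi'(scav)=scc'av.\tag{4.5}$$

Suppose that $cc'v\ne0$. Then $cc'av=acc'v\ne0$. By (4.2), we can choose $s\in R_j$ such that
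$$u=scc'av\ne0\quad\text{and}\quad\mathfrak m_ju=0.$$
By (4.4) and (4.5), $u=yv$ for some nonzero $y\in(e_{j+1})_K$.

Let $I'=\mathfrak m_jR_{j+1}$, a $G$-invariant ideal of $R_{j+1}$. Then $u\in I'_Kv$ and $I'u=0$. So $y\in X(e;j+1,I')$, contrary to the maximality of $j$. Hence $cc'v=0$. ∎

### Proof of Theorem B

Let $Y=\bigcup_{e\in\mathcal E}Y(e)$, with $Y(e)$ as in Proposition 4.4. Then $Y\subseteq(R_\ell)_K$. By Lemma 3.2, every product of three elements of $Y$ is zero.

Apply Lemma 3.3 with $m=3$ to the quadratic spaces $e_\ell$, for $e\in\mathcal E$. We obtain $1\ne D\trianglelefteq G$ with $[V,D;3]=0$. The group $D$ is generated by quadratic elements of the abelian group $A$, so it is elementary abelian. Finally, $D\cap Z(G)\ne1$. ∎

### Proof of Theorem C(2)

By Proposition 2.3 we may take $N\le M$, so that $N$ has class at most $2$. By Lemma 3.3 with $m=2$, it suffices to find nonzero $K$-subspaces $Y(e)\subseteq e_K$ with
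$$g*Y(e)=Y(geg^{-1})\quad\text{and}\quad Y(e)Y(e')=0.$$

Write $\mathfrak m=\mathfrak m_h$. For $x\in e$ and $x'\in e'$, Lemma 2.2 gives
$$(1+x')(1+x)(1-x')(1-x)=1+[x',x].$$
This commutator lies in $Z(N)$, so $[e',e]\subseteq e\cap\mathfrak m$. Put
$$Y_0(e)=\{y\in(e\cap\mathfrak m)_K:\ \mathfrak myv=0\}.$$
If $y\in Y_0(e)$ and $y'\in Y_0(e')$, then $yy'v=0$. Differentiating gives
$$yy'v_i=-(\partial_iy)y'v-(\partial_iy')yv=0,$$
because the derivatives lie in $\mathfrak m_K$. So we are done unless $Y_0(e)=0$ for all $e$, which we now assume.

Put $X(e)=X(e;h,\mathfrak m)$, which is nonzero by Lemma 4.2. In the notation of Lemma 4.3, $\xi'\xi V_K$ is an $R_h$-invariant subspace of $(e\cap\mathfrak m)_Kv$. If it were nonzero, (4.2) would give a nonzero element of $Y_0(e)$. Thus $\xi'\xi=0$.

Let $C$ be the subgroup of $N$ that centralizes every $X(e)$. By (4.3), $C\trianglelefteq G$. An element of $X(e)$ that commutes with $N$ lies in $(e\cap\mathfrak m)_K$, and hence in $Y_0(e)=0$. So $C<N$.

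Choose $a\in N\setminus C$ with $aC\in Z(G/C)$, and put
$$Y(e)=\{x-axa^{-1}:x\in X(e)\}\subseteq(e\cap\mathfrak m)_K.$$
By the choice of $a$, these spaces are nonzero and satisfy $g*Y(e)=Y(geg^{-1})$.

Let $c=x-axa^{-1}$ and $c'=x'-ax'a^{-1}$. Both commute with $a$. Conjugating $\xi'\xi=0$ by $a^{\pm1}$ gives
$$(\xi'\mp c')(\xi\mp c)=0.$$
Adding the two equations yields $2c'c=0$; compare [GHL, Lemma 4.1]. Hence $Y(e')Y(e)=0$. ∎

## 5. Proof of Theorem A

The reduction to modules follows [O1] and [GHL]. We include it for completeness.

**Lemma 5.1.** *Let $k\ge3$, $X=\mathfrak X_k(S)$, $V=\Omega_1(Z(X))$ and $G=S/X$.*

1. *$G$ acts faithfully on $V$, and no nontrivial normal subgroup $D$ of $G$ satisfies $[V,D;k-1]=1$.*
2. *Let $B$ have largest order among the abelian subgroups of $S$, or among the elementary abelian subgroups of $S$. If $B\not\le X$, then $BX/X$ is an offender on $V$.*

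*Proof.* (1) Suppose that $C_S(X)\not\le X$. Choose $Q\trianglelefteq S$ with $X<Q\le XC_S(X)$ and $|Q:X|=p$. Then
$$[C_S(X),Q]\le C_S(X)\cap X=Z(X)\le Z(Q).$$
So $Q$ extends a defining series for $X$, which is a contradiction.

Thus $\Omega_1(C_S(X))=V$. By the maximality of $X$, every normal subgroup $Q\ge X$ of $S$ with $[V,Q;k-1]=1$ equals $X$. In particular $C_S(V)=X$, and (1) follows.

(2) Put $B_0=B\cap X$. The group $B_0V$ is abelian, and it is elementary abelian if $B$ is. Hence
$$|B|\ge|B_0V|=\frac{|B_0||V|}{|B_0\cap V|}\ge\frac{|B_0||V|}{|C_V(B)|}.\qquad∎$$

Take $k=4$. By Lemma 5.1(1) and Theorem B, $G$ has no offender on $V$. By Lemma 5.1(2), $X=\mathfrak X_4(S)$ contains every abelian subgroup of largest order and every elementary abelian subgroup of largest order. In particular, $J(S)\le X$.

Let $B$ be an abelian subgroup of largest rank. Then $\Omega_1(B)\le J(S)\le X$, so $\Omega_1(B)V$ is elementary abelian. By maximality of rank, $V\le\Omega_1(B)$. Hence $B\le C_S(V)=X$.

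Finally, $p\ge5$ gives $\mathfrak X_4(S)\le\mathfrak X_p(S)=\mathfrak X(S)$. This proves Theorem A. ∎

## 6. What remains open

Lemma 5.1 with $k=3$, together with Theorem C(2), gives the following.

**Corollary 6.1.** *Let $p$ be odd. If $J(S)\mathfrak X_3(S)/\mathfrak X_3(S)$ has class at most $2$, then it is trivial. In particular, in any counterexample to Oliver's conjecture, $p=3$ and $J(S)\mathfrak X(S)/\mathfrak X(S)$ has class at least $3$.*

The full case $p=3$, and the Quadratic Conjecture for general odd $p$, remain open. Proposition 4.4 gives quadratic action on the generic vector, and Lemma 3.2 loses one degree in passing to the whole module. Avoiding that loss for the operators constructed here would prove both statements.
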